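\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\scC}{\mathscr{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dtop}{\dim_{\mathrm{top}}}

\title{Generic regularity of minimal hypersurfaces beyond dimension $8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for a $C^\infty$-generic metric on a closed manifold of
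dimension $n+1\ge 9$, the singular set of every locally stable minimal
hypersurface has topological dimension at most $n-8$. For closed
hypersurfaces in dimension $8$, this bound is the generic regularity
theorem of Li and Wang. As a consequence, every closed $9$-manifold
carries a dense set of metrics admitting a minimal hypersurface with at
most one singular point. We also find smooth minimal hypersurfaces for
generic metrics of positive Ricci curvature up to dimension $11$, when
$H_n(M;\ZZ_2)=0$. The main tool is a bound on the metric entropy of
minimal hypersurfaces whose singular set has no gaps.
\end{abstract}
\maketitle

\section{Introduction}

An area-minimizing hypersurface in $(M^{n+1},g)$ is smooth outside a
closed set of Hausdorff dimension at most $n-7$, by the work of J. Simons
\cite{Simons} and H. Federer \cite{Fed}. Schoen and Simon \cite{SS} proved
the same bound for stable hypersurfaces. It therefore holds for the
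hypersurfaces that Almgren--Pitts theory \cite{Pitts} produces in every
closed manifold. The bound is attained by cylinders over the Simons cone
\cite{BDG}. Moreover, L. Simon \cite{Simon} realized every closed subset
of $\RR^{n-7}$ as the singular set of a stable hypersurface, for a
suitable smooth metric. Two questions arise.

\medskip
\noindent\textbf{Q 1}: \textit{Are the singular sets of stable minimal
hypersurfaces smaller when the metric is generic?}

\smallskip
\noindent\textbf{Q 2}: \textit{Does a generic metric on a closed manifold
admit a smooth closed minimal hypersurface?}
\medskip

Both are settled in dimension $8$. N. Smale \cite{Smale} treated
homological minimizers, using the foliation of Hardt and Simon \cite{HS}.
Chodosh, Liokumovich and Spolaor \cite{CLS} answered Q 2 for positive
Ricci curvature. For a dense set of arbitrary metrics they found a
hypersurface with at most one singular point. Li and Wang \cite{LW1},
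building on \cite{Wang}, answered Q 2 in general. They later proved that
for a generic metric every closed locally stable minimal hypersurface is
smooth \cite{LW2}.

In higher dimensions, Chodosh, Mantoulidis and Schulze \cite{CMS} and
Chodosh, Mantoulidis, Schulze and Wang \cite{CMSW} proved that minimizers
in integral homology classes are generically smooth up to dimension $11$.
Their argument compares pairwise disjoint minimizers, and it does not
apply on a sphere, for example. For hypersurfaces that are not minimizing,
the results we know of \cite{CLS,CLW} remove only singular points whose
tangent cones have smooth links.

Our main result answers Q 1 in every dimension, with size measured by the
topological (covering) dimension $\dtop$. It needs no assumption on
topology, curvature, area or index.

\begin{Thm}[Main Theorem]\label{thm:main}
Let $M$ be a closed manifold of dimension $n+1\ge 9$. For a
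$C^\infty$-generic metric $g$, every locally stable minimal hypersurface
$\Sigma$ in any open subset of $(M,g)$ satisfies
\[
 \dtop \Sing(\Sigma)\le n-8 .
\]
The same holds for a generic metric in any given conformal class.
\end{Thm}

Only the empty set has dimension $-1$. So for closed hypersurfaces,
Theorem \ref{thm:main} extends the regularity theorems of \cite{LW1,LW2}
from $n=7$ to all $n\ge7$. In dimension $9$ it says that all singular sets
are totally disconnected. This allows local surgery, and gives the first
of our two results on Q 2.

\begin{Thm}\label{thm:nine}
Let $M$ be any closed $9$-manifold. A $C^\infty$-dense set of metrics on
$M$ admits a closed minimal hypersurface with at most one singular point.
If $H_8(M;\ZZ_2)\ne0$, an open and dense set of metrics admits a smooth
one.
\end{Thm}

The last assertion includes one-sided classes, such as the generator of
$H_8(\mathbb{RP}^9;\ZZ_2)$, which the statements of \cite{CMS,CMSW} do not
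cover. The second result has the same homological hypothesis as the main
theorem of \cite{LW1}.

\begin{Thm}\label{thm:eleven}
Let $M^{n+1}$ be closed, with $n\ge7$ and $H_n(M;\ZZ_2)=0$. Suppose that
$(M,g)$ contains no closed stable minimal hypersurface with nonempty
singular set. Then $g$ is a smooth limit of metrics admitting a closed
minimal hypersurface $\Sigma$ with
\begin{equation}\label{eq:small}
 \Sing(\Sigma)=\emptyset \ \text{ if } n+1\le 11,\qquad
 \dim_{\cH}\Sing(\Sigma)\le n-10-\epsilon_n \ \text{ if } n+1\ge12,
\end{equation}
where $\epsilon_n>0$ is the constant of \cite{CMSW}. In particular, if
$n+1\le11$, an open and dense subset of the metrics of positive Ricci
curvature on $M$ admits a smooth closed minimal hypersurface.
\end{Thm}

These results fall short of a complete answer to Q 2. We cannot remove the
last singular point in Theorem \ref{thm:nine}, or the hypothesis on $g$ in
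Theorem \ref{thm:eleven}. In both cases the obstruction is a stable
hypersurface that fails to minimize, on both sides, in every neighborhood
of its singular set. Also, Theorem \ref{thm:main} does not lower the
Hausdorff dimension of the singular set.

\subsection{Some conventions}
Metrics are smooth, $M$ is connected, and generic means residual. A
\emph{minimal hypersurface} in an open set $U$ is a smooth embedded
hypersurface $\Sigma$ of locally finite area, stationary in $U$, such that
$\Sing(\Sigma)=(\overline\Sigma\setminus\Sigma)\cap U$ is
$\cH^{n-2}$-null. We take $\Sigma$ to be the whole regular part of its
closure, and call it \emph{closed} if $U=M$. It is \emph{locally stable}
if it is stable near each point of $U$.

We set $k:=n-7$. In $\RR^{n+1}$, balls and distances are Euclidean, and
$X_{x,r}:=(X-x)/r$.

\subsection{Sketch of proof}
The proof of Theorem \ref{thm:main} has three steps.

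\smallskip
\noindent\textbf{Step 1.} A singular set of topological dimension $k$
contains a piece without gaps. At every point and scale of this piece,
$\Sigma$ is close to a cylinder $\bC_0\times\RR^k$ and the singular set is
close to the whole axis.

\smallskip
\noindent\textbf{Step 2.} The distance between two such pieces cannot
concentrate near the axis, once it is divided by a suitable weight. The
exponent of the weight varies with the point and the scale, so tangent
cones need not be unique. It follows that these pieces fall into only
$\exp(|\log\delta|^N)$ classes of diameter $\delta$.

\smallskip
\noindent\textbf{Step 3.} We place $r^{-1/4}$ tiny bumps in the metric
along the axis, at scale $r$. If the piece survived every choice of bumps,
we would obtain $2^{cr^{-1/4}}$ pieces separated by a power of $r$. This
contradicts Step 2.
\smallskip

The gap between the first two growth rates of Jacobi fields, which we use
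in Step 2, is the mechanism of \cite{Wang,LW1,LW2}. Step 1 uses cone
splitting as in \cite{CN} and the rectifiability theorem of \cite{NV}.
Step 3 is in the spirit of the classical comparison between the entropies
of smooth and analytic functions \cite{KT}. Theorems \ref{thm:nine} and
\ref{thm:eleven} follow the strategy of \cite{CLS}, with \cite{CMSW} in
place of \cite{HS}.

\section{Preliminaries}

\subsection{Stable Minimal Hypersurfaces}
Besides the monotonicity formula and Allard's theorems \cite{All}, we use
the following facts.
\begin{enumerate}
\item[(F1)] (Schoen--Simon \cite{SS}) Stable minimal hypersurfaces with
locally bounded area subconverge to a stable minimal hypersurface, with
integer multiplicities and singular set of Hausdorff dimension at most
$k$. The convergence is smooth near regular points of the limit.
\item[(F2)] (Ilmanen \cite{Ilm}) Tangent cones of a locally stable minimal
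hypersurface have multiplicity one. If the supports of two stationary
integral $n$-varifolds meet in an $\cH^{n-2}$-null set, they are disjoint.
\item[(F3)] (Naber--Valtorta \cite{NV}) If $\Sigma$ is locally stable,
then $\Sing(\Sigma)$ is countably $k$-rectifiable. At $\cH^k$-a.e.\
singular point $x$ there is one $k$-plane $P_x$ along which all tangent
cones are invariant.
\end{enumerate}

\subsection{Jacobi Fields on Cylinders}
Let $k\ge1$. Denote by $\scC_\Lambda$ the set of all rotations $\bC$ of
cylinders $\bC_0\times\RR^k$, where $\bC_0\subset\RR^8$ is a nonflat
stable cone of density at most $\Lambda$. The link $\Gamma$ of $\bC_0$ is
smooth and connected. The set $\scC_\Lambda$ is compact under smooth,
multiplicity one convergence of links; see \cite[Section 4]{LW1} or
\cite[Section 2.1]{LW2}. We write $P_\bC$ for the axis of $\bC$ and
$\rho=\dist(\cdot,P_\bC)$.

Let $\mu_1<\mu_2\le\cdots$ be the eigenvalues of
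$-(\Delta_\Gamma+|A_\Gamma|^2)$, with orthonormal eigenfunctions $\phi_j$
and $\phi_1>0$. By stability there are real numbers $\gamma_j\ge-\frac52$
with $\gamma_j(\gamma_j+5)=\mu_j$. Since $\bC$ is not flat, $\gamma_1<0$.
So the interval
\[
 I(\bC):=\big(\max\{0,-\gamma_2\},\,-\gamma_1\big)\subset(0,\tfrac52)
\]
is nonempty, and its endpoints depend continuously on $\bC$. In
coordinates $(\rho,\theta,y)\in\RR_+\times\Gamma\times\RR^k$, the Jacobi
operator is
\[
 L_\bC=\partial_\rho^2+6\rho^{-1}\partial_\rho
 +\rho^{-2}(\Delta_\Gamma+|A_\Gamma|^2)+\Delta_y .
\]

\begin{Lem}\label{lem:liouville}
Let $\beta\in I(\bC)$. Suppose that $L_\bC v=h$ and $|v|\le C\rho^{-\beta}$
on $\bC\setminus P_\bC$, where $h\in C_c^\infty(\bC\setminus P_\bC)$ does
not change sign. Then $h=0$ and $v=0$.
\end{Lem}
\begin{proof}
Put $v_j=\int_\Gamma v\phi_j$ and $h_j=\int_\Gamma h\phi_j$. Let
$w=\rho^{-\gamma_1}v_1$, $a=6+2\gamma_1\ge1$ and
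$\kappa=-\gamma_1-\beta>0$. Then
\begin{equation}\label{eq:w}
 (\rho^a w_\rho)_\rho+\rho^a\Delta_y w=\rho^{a-\gamma_1}h_1,
 \qquad |w|\le C\rho^\kappa .
\end{equation}
Choose $\rho_0$ with $h=0$ for $\rho\le2\rho_0$. For $\rho\le\rho_0$,
interior estimates give $|w_\rho|\le C\rho^{\kappa-1}$. Hence $w$ and
$\rho^aw_\rho$ tend to zero uniformly as $\rho\to0$.

Let $\tilde w$ be the convolution of $w$, in $y$, with a Schwartz function
whose Fourier transform has compact support. Bernstein's inequality gives
$\|\Delta_y\tilde w(\rho,\cdot)\|_\infty\le C\|\tilde w(\rho,\cdot)\|_\infty$.
Integrating \eqref{eq:w} twice, we see that
$m(\rho)=\sup_{s\le\rho}\|\tilde w(s,\cdot)\|_\infty$ satisfies
$m(\rho)\le C\int_0^\rho s\,m(s)\,ds$ for $\rho\le\rho_0$. By Gronwall's
lemma $\tilde w=0$ there. The Schwartz function was arbitrary, so $w=0$
for $\rho\le\rho_0$.

Now $w$ is analytic outside a compact box in $\RR_+\times\RR^k$, and the
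complement of the box is connected. So $w$ has compact support.
Integrating \eqref{eq:w} gives $\int\rho^{a-\gamma_1}h_1=0$. Thus $h=0$,
and then $w=0$ by analyticity.

For $j\ge2$, the bounded function $u=\rho^\beta v_j$ solves
\[
 \rho^2(u_{\rho\rho}+\Delta_yu)+(6-2\beta)\rho u_\rho
 +\big(\beta(\beta-5)-\mu_j\big)u=0 .
\]
The last coefficient is negative, because $-\frac52<-\beta<\gamma_j$. The
equation is invariant under dilations and under translations in $y$. After
passing to a limit of such transforms of $u$, we may assume that $\sup|u|$
is attained. The maximum principle then gives $u=0$.
\end{proof}

\subsection{Caccioppoli Sets and Min-max Theory}
Caccioppoli sets carry the $L^1$ topology, and a \emph{path} is a
continuous one-parameter family of them. The width $W$ is the infimum of
$\sup_s\Per(E_s)$ over all paths from $\emptyset$ to $M$. Almgren--Pitts
theory, in the form given in \cite{CLS}, yields the following.

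\begin{Thm}\label{thm:minmax}
$(M,g)$ contains a connected closed locally stable minimal hypersurface of
area at most $W$.
\end{Thm}

We also need the interpolation lemma of \cite{CLS}, restated in
\cite[Section 2.2]{LW1}. Given $L,\eps>0$, there is $\delta>0$ with this
property: two nested sets of perimeter at most $L$, at $L^1$ distance at
most $\delta$, are joined by a nested path whose perimeter exceeds the
larger of the two by at most $\eps$. Because
\begin{equation}\label{eq:submod}
 \Per(E\cap F)+\Per(E\cup F)\le\Per(E)+\Per(F),
\end{equation}
the same holds for sets $E,F$ that are not nested. Indeed, one passes
through whichever of $E\cap F$ and $E\cup F$ has less perimeter. The
resulting path stays between $E\cap F$ and $E\cup F$.

\begin{Lem}\label{lem:descent}
Let $\mathcal X=\{E:\Omega_-\subset E\subset\Omega_+\}$, let
$E_1\in\mathcal X$, and let $\lambda>\Per(E_1)$. Then a path in
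$\mathcal X$ with $\sup\Per<\lambda$ joins $E_1$ to an $L^1$-local
minimizer $E$ of $\Per$ on $\mathcal X$, with $\Per(E)\le\Per(E_1)$.
\end{Lem}
\begin{proof}
Minimize perimeter among the endpoints of all such paths. Apply
interpolation with $\eps<\lambda-\Per(E_1)$. It shows that the limit $E$
of a minimizing sequence is again an endpoint. It also shows that any set
in $\mathcal X$ close to $E$ with less perimeter would be an endpoint.
\end{proof}

Our only input on minimizers is the following theorem.

\begin{Thm}[{\cite[Theorem 1.2]{CMSW}}]\label{thm:cmsw}
Let $(N^{n+1},g)$ be closed and oriented, and let
$0\ne\alpha\in H_n(N;\ZZ)$. There are metrics arbitrarily $C^\infty$-close
to $g$ for which the support of every mass minimizer in $\alpha$ satisfies
\eqref{eq:small}.
\end{Thm}

\section{Generation of Cylindrical Pieces}

In this section and the next, $k\ge1$. Fix $\Lambda$, and let
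$\zeta(z)=\max\{1-|z|,0\}$.

\begin{Def}\label{def:piece}
Let $g$ be a metric on $B_{40}$ with $\|g-g_{\rm Euc}\|_{C^4}\le\eps$. An
\textbf{$\eps$-cylindrical piece} for $g$ is a pair $(V,S)$ of the
following kind. $V$ is a $g$-stationary integral $n$-varifold of mass at
most $\Lambda$, with support $\Sigma$. $S$ is a relatively closed set that
meets $\overline B_1$. For all $x\in S\cap B_{10}$ and $0<r\le10$, there
is $\bC\in\scC_\Lambda$ such that
\begin{enumerate}
\item[(a)] $|\dist(\cdot,\Sigma_{x,r})-\dist(\cdot,\bC)|\le\eps$ and
$|\dist(\cdot,S_{x,r})-\dist(\cdot,P_\bC)|\le\eps$ on $B_1$;
\item[(b)] $\big|\int\zeta\,d\|V_{x,r}\|-\int_\bC\zeta\big|\le\eps$.
\end{enumerate}
We write $d=\dist(\cdot,S)$.
\end{Def}

The next three properties follow from Allard's theorems and the
compactness of $\scC_\Lambda$. Condition (b) ensures multiplicity one.
\begin{enumerate}
\item[(P1)] The set of metrics that admit an $\eps$-cylindrical piece is
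closed.
\item[(P2)] There is $c=c(\Lambda)>0$ such that, if $\eps$ is small and
$y\in\Sigma\cap B_4\setminus S$, then $V$ is a single graph in
$B_{cd(y)}(y)$, with multiplicity one and scale-invariant $C^3$ bounds.
\item[(P3)] Let $(V_j,S_j)$ be $\eps_j$-cylindrical, with $\eps_j\to0$.
Let $x_j\in S_j\cap B_{10}$ and $r_j\to0$. Along a subsequence,
$(\Sigma_j)_{x_j,r_j}\to\bC\in\scC_\Lambda$ and
$(S_j)_{x_j,r_j}\to P_\bC$. Away from $P_\bC$ the convergence is in
$C^3_{\rm loc}$ and has multiplicity one.
\end{enumerate}

Fix a finite atlas of $M$. Let $\mathcal U$ be the countable set of pairs
$(\Phi,\lambda)$, where $\lambda>0$ is rational and
$\Phi:\overline B_{40}\to M$ is a chart of the atlas composed with an
invertible rational affine map.

\begin{Prop}\label{prop:gen}
Let $\Sigma$ be a locally stable minimal hypersurface in an open subset of
$(M,g)$, with $\dtop\Sing(\Sigma)\ge k$. Then there is an integer
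$\Lambda$ such that, for every $\eps>0$, the metric $\lambda\Phi^*g$ admits
an $\eps$-cylindrical piece for some $(\Phi,\lambda)\in\mathcal U$.
\end{Prop}
\begin{proof}
We use the sum theorem \cite[Chapter III]{HW}: a countable union of
compact sets of dimension less than $k$ has dimension less than $k$. It
lets us restrict to a compact part of $\Sing(\Sigma)$. There the area
ratios at small scales are bounded, and this bound fixes $\Lambda$. We
then choose constants in the order $\eps\gg\eta\gg\delta$. Below, $o(1)$
denotes a quantity that tends to zero with $\eta$.

Let $\theta(x,r)$ be a smoothed area ratio that is continuous in $x$,
nondecreasing in $r$, and tends to the density $\Theta(x)$ as $r\to0$.
Countably many compact sets of the form
\[
 Z=\{x\in\Sing(\Sigma)\cap\Phi(\overline B_1):\
 \Theta(x)\ge\theta_0,\ \theta(x,r_0)\le\theta_0+\delta\}
\]
cover our part of $\Sing(\Sigma)$. Here $\Phi$ ranges over charts in which
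$\Sigma$ is stable and $\lambda\Phi^*g$ is $\delta$-close to Euclidean in
$C^4$. Fix one such $Z$ with $\dtop Z\ge k$, and work in its chart.

Call a map $F:Z\cap\partial B_r(x)\to\RR^k\setminus\{0\}$ \emph{essential}
if it has no extension $Z\cap\overline B_r(x)\to\RR^k\setminus\{0\}$. By
Borsuk's homotopy extension theorem, this depends only on the homotopy
class of $F$. For $x\in Z$ and $r\le\delta r_0$, call $(x,r)$ \emph{good}
if there is $\bC\in\scC_\Lambda$ such that
\begin{enumerate}
\item[(G1)] $\Sigma_{x,r}$ is $\eta$-close to $\bC$ as a varifold in
$B_{10}$;
\item[(G2)] $\pi_\bC(\cdot-x)$ is essential on $Z\cap\partial B_r(x)$,
where $\pi_\bC$ is the orthogonal projection onto $P_\bC\cong\RR^k$.
\end{enumerate}
By (G1) and Allard's theorem, $Z_{x,r}\cap B_9$ lies within $o(1)$ of
$P_\bC$. So (G2) remains true for $\pi_\bC(\cdot-x)-p$ whenever
$p\in P_\bC$ and $|p|\le r/2$. Each of these maps therefore has a zero in
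$Z\cap B_r(x)$. Consequently
\begin{equation}\label{eq:nogap}
 P_\bC\cap\overline B_{1/2}\ \text{ lies within $o(1)$ of } Z_{x,r}.
\end{equation}

\smallskip
\noindent\textbf{Claim 1.} \textit{A good pair exists.}

By (F2), (F3) and Allard's theorem, $\cH^k$-a.e.\ $x\in Z$ has the
following property. All tangent cones at $x$ are multiplicity one
cylinders with axis $P_x$, and $\dist(z-x,P_x)/|z-x|\to0$ as $z\to x$ in
$Z$.

Since $\dtop Z\ge k$, some continuous map $F:Z\to\RR^k$ has a stable
value, that is, a value taken by all uniformly close maps
\cite[Theorem VI.2]{HW}. After approximation, $F$ is smooth on
$\RR^{n+1}$ and has an open set of stable values. By the area formula we
can choose a stable value $w$ such that every $x\in Z\cap F^{-1}(w)$ has
the property above and $DF(x)|_{P_x}$ is invertible. These points are
isolated in the compact fiber, so there are finitely many.

Suppose that each of them is the center of arbitrarily small spheres on
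which $F-w$ is not essential. Take the extensions and truncate them
radially so that they have small norm. This gives arbitrarily small
perturbations of $F$ that omit $w$, which is impossible. So for some such
$x$, the map $F-w$ is essential on $Z\cap\partial B_r(x)$ for all small
$r$. There it is homotopic to $DF(x)$ composed with the projection onto
$P_x$. Hence $(x,r)$ is good for small $r$.

\smallskip
\noindent\textbf{Claim 2.} \textit{If $(x,r)$ is good and
$x'\in Z\cap B_{r/4}(x)$, then $(x',r/8)$ is good.}

By \eqref{eq:nogap}, $Z\cap B_{r/8}(x')$ contains $k+1$ points, including
$x'$, in uniformly general position. Consider a blow-up sequence of this
situation with $\delta\to0$. By the definition of $Z$ and monotonicity,
the limit is a cone about each of the $k+1$ points. So it is invariant
along a $k$-plane. By (F1) it is a multiple of a stable cylinder, and it
is not flat because $x'$ is singular.

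Thus, for $\delta$ small, $\Sigma_{x',r/8}$ is $\eta$-close to $m\bC'$ for
some $\bC'\in\scC_\Lambda$ and some integer $m$. It is also $o(1)$-close
to $\bC$. By compactness of $\scC_\Lambda$, we get $m=1$, and $P_{\bC'}$
is $o(1)$-close to $P_\bC$. This proves (G1).

The map $\pi_\bC(\cdot-x')$ is essential on $Z\cap\partial B_r(x)$. It has
no zero in $Z\cap\overline B_r(x)\setminus B_{r/8}(x')$. So it is
essential on $Z\cap\partial B_{r/8}(x')$. There it is homotopic to
$\pi_\bC\circ\pi_{\bC'}(\cdot-x')$, which proves (G2).

\smallskip
Let $(x,r)$ be good. By Claim 2, $(x',8^{-i}r)$ is good for all
$x'\in Z\cap B_{r/4}(x)$ and all $i\ge1$. By (G1) and \eqref{eq:nogap},
conditions (a) and (b) hold with $S=Z$ at all these points and all scales
up to $r/16$. A rational rescaling of a much smaller ball near $x$ gives
the required piece.
\end{proof}

\section{Metric Entropy of Cylindrical Pieces}

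The goal of this section is the following result. All constants depend
only on $n$ and $\Lambda$ unless stated otherwise.

\begin{Prop}\label{prop:meager}
There is $\eps=\eps(\Lambda)>0$ such that, for each
$(\Phi,\lambda)\in\mathcal U$, the set of metrics $g$ on $M$ for which
$\lambda\Phi^*g$ admits an $\eps$-cylindrical piece is closed and nowhere
dense. It is also nowhere dense in each conformal class.
\end{Prop}

\subsection{A Weight with Variable Exponent}
The map $\bC\mapsto\dist(\cdot,\bC)$ embeds the compact set $\scC_\Lambda$
in $C^0(\overline B_1)$. Approximate the midpoint of $I(\bC)$ uniformly by
a Lipschitz function on the image, then extend and truncate. This gives an
$\ell$-Lipschitz function $b:C^0(\overline B_1)\to[0,\frac52]$ with
$b(\dist(\cdot,\bC))\in I(\bC)$ for all $\bC\in\scC_\Lambda$. For a piece
$(V,S)$ and $y\in B_4\setminus S$, define
\[
 \omega(y):=\exp\int_{d(y)}^5 b\big(\dist(\cdot,\Sigma_{y,s})\big)\frac{ds}{s},
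 \qquad\text{so that}\qquad 1\le\omega\le(5/d)^{5/2}.
\]

\begin{Lem}\label{lem:weight}
In \textup{(P3)}, suppose that $y_j\in B_3$ and
$r_j=d_j(y_j)=|y_j-x_j|$. Let $\beta=b(\dist(\cdot,\bC))$. Then, locally
uniformly in $z\in\RR^{n+1}\setminus P_\bC$,
\[
 \limsup_j\frac{\omega_j(x_j+r_jz)}{\omega_j(y_j)}\le e^{2\ell}\rho(z)^{-\beta}.
\]
\end{Lem}
\begin{proof}
We may assume $z_j:=(y_j-x_j)/r_j\to z_0$, where $\rho(z_0)=1$. Let
$F_j(z,s)$ be the value of $b$ in the integrand, at the point $x_j+r_jz$
and the scale $r_js$. Then $|F_j(z,s)-F_j(z_j,s)|\le\ell|z-z_j|/s$. So the
scales $s\ge R$ contribute at most $\ell|z-z_j|/R$ to the logarithm of the
ratio.

On bounded scales, $F_j(z,s)\to F(z,s):=b(\dist(\cdot,\bC_{z,s}))$. Since
$\bC$ is a cone invariant along its axis,
$|F(z,s)-\beta|\le\ell\rho(z)/s$. Hence
\[
 \int_{\rho(z)}^RF(z,s)\frac{ds}s-\int_1^RF(z_0,s)\frac{ds}s
 \le-\beta\log\rho(z)+2\ell .
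\]
Now let $R\to\infty$.
\end{proof}

\subsection{A Non-concentration Estimate}
Fix a smooth function $\varphi$ with $\varphi=1$ on $[0,\frac18]$,
$\varphi'<0$ on $(\frac18,1)$, and $\varphi=0$ on $[1,\infty)$. Define the
\emph{bump} $f_{z,r}(x)=\varphi(|x-z|/r)$.

Choose $R_0\ge10$ so large that the following holds. Whenever
$\bC\in\scC_\Lambda$, $\dist(z,\bC)\in[\frac14,\frac34]$ and
$\rho(z)\ge R_0$, the set $\bC\cap B_1(z)$ is a nearly flat disc on which
$(x-z)\cdot\nu\ne0$. Then $\partial_\nu f_{z,1}$ does not change sign on
$\bC$ and is not identically zero. We call $f_{z,r}$ \emph{adapted} to
$(V,S)$ if $z\in B_2$ and
\[
 \dist(z,\Sigma)\in[r/4,3r/4],\qquad d(z)\in[R_0r,4R_0r].
\]

Let $(V,S)$ and $(V',S')$ be $\eps$-cylindrical pieces for $g$ and
$e^{2f}g$. To this ordered pair we attach the function
\[
 q(y):=\dist(y,\Sigma')/\omega(y),\qquad y\in\Sigma\cap B_4\setminus S .
\]
We consider two situations.
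\begin{enumerate}
\item[(i)] $f$ is arbitrary. We put $E=\sup|Df|$.
\item[(ii)] $f$ is a linear combination of bumps adapted to $(V,S)$. They
have a common radius $r\le\eps$, and their centers are at least $\sqrt r$
apart. We put $E=0$.
\end{enumerate}

\begin{Lem}\label{lem:key}
There is $K\ge1$ such that the following holds for all small $\eps$, in
both situations. If $y\in\Sigma\cap B_3$ and $0<Kd(y)\le1$, then
\[
 q(y)\le\tfrac14\sup_{B_{Kd(y)}(y)}q+KE .
\]
\end{Lem}
\begin{proof}
Suppose that the inequality fails at $y_j$ with $K=j$ and $\eps=1/j$. Put
$r_j=d_j(y_j)$ and $\tau_j=\dist(y_j,\Sigma_j')/r_j>0$. Rescale by $r_j$
about a point of $S_j$ nearest to $y_j$, keeping the same names for the
rescaled objects. By (P3) we may assume $\Sigma_j\to\bC$ and
$y_j\to z_0\in\bC\setminus P_\bC$. The failure of the inequality gives
$E_j\le r_j\tau_j/j$. With Lemma \ref{lem:weight} it also gives
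\begin{equation}\label{eq:decay}
 \dist(z,\Sigma_j')\le\big(4e^{2\ell}\rho(z)^{-\beta}+o(1)\big)\tau_j
 \qquad (z\in\Sigma_j),
\end{equation}
locally uniformly away from $P_\bC$. Here $\beta\in I(\bC)$.

\smallskip
\noindent\textbf{Claim.} \textit{$\Sigma'_j\to\bC$, and hence $\tau_j\to0$.}

Apply \eqref{eq:decay} near a point $z\in\bC$ with
$4e^{2\ell}\rho(z)^{-\beta}\le\frac14$. The triangle inequality gives
$\tau_j\le|z-z_0|+1+\tau_j/2$ for large $j$. So $\tau_j$ is bounded.

By (P2) and (P3), $\Sigma_j'$ subconverges to $p+\bC'$ for some vector
$p$. Here $\bC'$ is a hyperplane if $S_j'$ escapes to infinity, and
$\bC'\in\scC_\Lambda$ otherwise. Passing to the limit in \eqref{eq:decay}
at the point $Rz$, we get
\[
 R\,\dist(z-p/R,\bC')\le C R^{-\beta}\rho(z)^{-\beta}
 \qquad(z\in\bC\setminus P_\bC,\ R>0).
\]
Let $R\to\infty$. First we find $\bC\subset\bC'$. Since $\bC$ is not flat
and links are connected, $\bC'=\bC$. The left side then tends to
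$|p\cdot\nu(z)|$, and the right side tends to zero because $\beta>0$. So
$p$ is tangent to $\bC$ everywhere, and $p+\bC=\bC$. This proves the claim.

\smallskip
On larger and larger compact subsets of $\bC\setminus P_\bC$, write
$\Sigma_j$ and $\Sigma'_j$ as graphs of $u_j$ and $u_j'$. Put
$v_j=(u_j'-u_j)/\tau_j$. Then $|v_j|\le C\rho^{-\beta}+o(1)$, and
$|v_j|\to1$ at the base point of $y_j$. With respect to $g_j$, the mean
curvature of $\Sigma_j$ is zero and that of $\Sigma_j'$ is
$\pm n\,\partial_\nu f_j$. Subtracting the two equations gives
\[
 L_jv_j=h_j:=\pm n\,\partial_\nu f_j/\tau_j,
\]
where the coefficients of the linear operators $L_j$ converge locally
uniformly to those of $L_\bC$.

In situation (i), $|h_j|\le Cr_jE_j/\tau_j\to0$.

In situation (ii), let $s_j$ be the rescaled radius of the bumps. If
$s_j\to0$, the bumps approach the axis. If $s_j\to\infty$, they escape to
infinity. In both cases $h_j$ vanishes on each compact set for large $j$.
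If $s_j$ has a positive finite limit, the distances between the rescaled
centers tend to infinity. So at most one bump stays at bounded distance.
If one does, then $h_j=m_j(h+o(1))$ for real numbers $m_j$, where $h\ne0$
has compact support in $\bC\setminus P_\bC$ and does not change sign. The
$m_j$ are bounded, since otherwise $v_j/m_j\to0$ would give $h=0$.

In every case, $W^{2,p}$ estimates give a limit $v$ with $|v(z_0)|=1$ that
satisfies the hypotheses of Lemma \ref{lem:liouville}. This is a
contradiction.
\end{proof}

From now on we fix $K$, and we fix $\eps$ small, in particular
$\eps\ll1/R_0$.

\subsection{Counting Pieces}

\begin{Lem}\label{lem:entropy}
There is $N$ such that the following holds for all small $\delta>0$. Let
$\mathcal A$ be a family of $\eps$-cylindrical pieces. Suppose that each
ordered pair from $\mathcal A$ is in situation \textup{(i)} with
$KE\le\delta^2$, or in situation \textup{(ii)} with
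$r\le|\log\delta|^{-2}$. Then $\mathcal A$ splits into at most
$\exp(|\log\delta|^N)$ classes such that, for each ordered pair in the
same class, $q\le\delta$ on $B_{5/2}$ and
\begin{equation}\label{eq:haus}
 \sup_{\Sigma\cap B_2}\dist(\cdot,\Sigma')
 +\sup_{S\cap B_2}\dist(\cdot,S')\le C\delta^{2/7}.
\end{equation}
\end{Lem}
\begin{proof}
Let $J=\lceil\log_2(1/\delta)\rceil$ and $\sigma=1/(4J)$. For
$0\le i\le J$, put $U_i=B_{3-2i\sigma}$ and $t_i=2^{-i}\sigma^2$. Note
that $\delta^2\le t_J/4$. We construct successively finer partitions such
that, at stage $i$, every ordered pair in a class satisfies $q\le t_i$ on
$U_i$.

The functions $\dist(\cdot,\Sigma)$ and $d$ are bounded and $1$-Lipschitz
on $B_4$. Sort $\mathcal A$ so that they vary by at most $\sigma^2$ within
a class. This takes at most $\exp(C\sigma^{-2n-2})$ classes. Since
$\omega\ge1$, it completes stage $0$.

Consider a class at stage $i$, and fix a member $(V_0,S_0)$. By (P2) and
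stage $0$, every member is the graph of a function $u$ over
$\Sigma_0\cap U_i\cap\{d_0\ge\sigma/4K\}$. The bound $q\le t_i$ gives
$|u|\le C\sigma^{-5/2}t_i$. The function $u$ solves a linear elliptic
equation whose coefficients are controlled at scale $\sigma$. Its right
side is at most $C\delta^2$ in situation (i). In situation (ii) the right
side is zero, because the bumps lie in $\{d_0\le5R_0r\}$ and $r\ll\sigma$.
Interior estimates therefore give
\[
 |\nabla u|\le C\sigma^{-7/2}t_i\quad\text{on }
 \Sigma_0\cap B_{3-(2i+1)\sigma}\cap\{d_0\ge\sigma/2K\}.
\]
Record the values of $u$ on a net of mesh $c\sigma^{7/2}$ in this set,
rounded to multiples of $t_i/100$. For a suitable constant $N_1$, this
splits the class into at most $\exp(\sigma^{-N_1})$ subclasses.

Take an ordered pair in one subclass and a point $y\in\Sigma\cap U_{i+1}$.
If $d(y)\ge\sigma/K$, then $q(y)\le\dist(y,\Sigma')\le t_i/4$ by
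construction. If $d(y)<\sigma/K$, then $B_{Kd(y)}(y)\subset U_i$, and Lemma
\ref{lem:key} gives $q(y)\le t_i/4+\delta^2\le t_{i+1}$. This completes
stage $i+1$.

At stage $J$ we have $U_J=B_{5/2}$ and $t_J\le\delta$. The number of
classes is at most $\exp(C\sigma^{-2n-2}+J\sigma^{-N_1})$, as required.

It remains to prove \eqref{eq:haus}. Put $s=\delta^{2/7}$. By condition
(a), each $y\in\Sigma\cap B_{9/4}$ lies within $4s$ of a point of $\Sigma$
where $d\ge s$. So $\dist(y,\Sigma')\le4s+\delta(5/s)^{5/2}\le Cs$.

Finally, suppose that $x\in S\cap B_2$ and $\dist(x,S')\ge T^2s$. By (P2)
for $\Sigma'$ and the bound just proved, $\Sigma_{x,Ts}\cap B_1$ lies
within $C/T$ of a hyperplane. For a large constant $T$ this contradicts
(a), because the cylinders in $\scC_\Lambda$ are uniformly nonflat.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:meager}]
The set is closed by (P1). Suppose that it has an interior point $g$,
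possibly relative to a conformal class. We work in the chart. There is an
integer $l$ such that $e^{2f}g$ admits an $\eps$-cylindrical piece for all
$f\in C_c^\infty(B_3)$ with sufficiently small $C^l$ norm. Let $p=l+20$.
In this proof, constants may depend on $l$. For small $r$, define
\[
 G=\tfrac{r}{100n}\ZZ^{n+1}\cap B_2,\qquad
 g_a=\exp\Big(2r^p\sum_{z\in G}a_zf_{z,r}\Big)g\qquad(a\in\{0,1\}^G).
\]
The bumps have bounded overlap, so the exponent has $C^l$ norm at most
$Cr^{20}$. For each $a$ we can therefore choose a piece $(V_a,S_a)$ for
$g_a$.

Each ordered pair of these pieces is in situation (i), with
$E\le Cr^{p-1}$. Apply Lemma \ref{lem:entropy} with $\delta=r^7$. It
splits $\{0,1\}^G$ into at most $\exp(C|\log r|^N)$ classes, in each of
which \eqref{eq:haus} holds with right side $Cr^2$. Fix one class
$\mathcal Q$.

\smallskip
\noindent\textbf{Claim 1.} \textit{There is a set $G'\subset G$ of
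$m\ge cr^{-1/4}$ points, at least $\sqrt r$ apart, whose bumps are adapted
to every member of $\mathcal Q$.}

Take one member $(V,S)$. By (a), every ball $B_s(x)\subset B_2$ with
$x\in S$ contains two disjoint balls of radius $s/4$ centered on $S$.
Start from a ball of radius $\frac1{10}$ centered on $S\cap\overline B_1$,
and iterate. We obtain $cr^{-1/4}$ points of $S$ that are $2\sqrt r$
apart. Near each of them, (a) at scale $4R_0r$ gives $z\in G$ with
$|\dist(z,\Sigma)-r/2|\le r/8$ and $|d(z)-2R_0r|\le r$. By
\eqref{eq:haus}, these bumps are adapted to all members of $\mathcal Q$.

\smallskip
\noindent\textbf{Claim 2.} \textit{At most $\exp(C|\log r|^N)$ members of
$\mathcal Q$ have given values on $G\setminus G'$.}

Any two such members are in situation (ii). Apply Lemma \ref{lem:entropy}
to them with $\delta=r^{3p+10}$. It is enough to show that each resulting
class has only one member.

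Suppose that $a$ and $a'$ lie in the same class and differ at $z\in G'$.
Near $z$ we have $g_{a'}=\exp(\pm2r^pf_{z,r})g_a$. So at the point of
$\Sigma_{a'}$ nearest to $z$, the $g_a$-mean curvature of $\Sigma_{a'}$
has modulus at least $cr^{p-1}$.

On the other hand, near that point $\Sigma_a$ and $\Sigma_{a'}$ are graphs
over a disc of radius $cr$, with scale-invariant $C^3$ bounds. Since
$q\le\delta$, they differ by at most $C\delta r^{-5/2}$. Interpolating
between $C^0$ and $C^3$, their $g_a$-mean curvatures differ by at most
$Cr^{-1}(\delta r^{-7/2})^{1/3}\le Cr^{p+1}$. As $\Sigma_a$ is
$g_a$-minimal, this is a contradiction for small $r$.

\smallskip
By the two claims, $|\mathcal Q|\le2^{|G|-cr^{-1/4}}\exp(C|\log r|^N)$.
Summing over all classes gives
\[
 2^{|G|}\le2^{|G|-cr^{-1/4}}\exp(C|\log r|^N),
\]
which is false for small $r$.
\end{proof}

\section{Surgery and Candidate Minimal Hypersurfaces}

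We say that a Caccioppoli set $\Omega$ is \emph{minimizing} in an open set
$O$ if $\Per(E)\ge\Per(\Omega)$ whenever $E\Delta\Omega\Subset O$. The
next notion is a variant of the failure of one-sided homotopy minimality
in \cite{CLS}.

\begin{Def}
$\Omega$ is \textbf{inner reducible} in an open set $U$ if there are
$\eta>0$ and a compact set $Y\subset U$ with the following property. For
every $\tau>0$ there is a path with
$\Omega\setminus Y\subset E_s\subset\Omega$ and
\[
 E_0=\Omega,\qquad \sup_s\Per(E_s)\le\Per(\Omega)+\tau,\qquad
 \Per(E_1)\le\Per(\Omega)-\eta .
\]
It is \textbf{outer reducible} if its complement is inner reducible.
\end{Def}

\subsection{Minimizers with an Obstacle}

\begin{Lem}\label{lem:obstacle}
Suppose that $\partial\Omega=\overline\Sigma$ in $U$, where $\Sigma$ is
weakly mean convex and is a minimal hypersurface near its singular set
$S$. Let $E\subset\Omega$ be an $L^1$-local minimizer of perimeter among
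subsets of $\Omega$, for variations compactly supported in $U$. Then one
of the following holds in $U$.
\begin{enumerate}
\item $\partial E$ contains a component of $\Sigma$, and that component is
minimal.
\item $\partial E$ is empty or is a locally stable minimal hypersurface
whose closure misses $\overline\Sigma$. Each compact subset of its singular
set has a neighborhood in which $E$ is minimizing.
\end{enumerate}
\end{Lem}
\begin{proof}
In a small ball about a point of $\Sigma$, the outside of $\Omega$ is
foliated by mean convex graphs. So enlarging $\Omega$ in this ball cannot
decrease its perimeter. By \eqref{eq:submod}, $\Per(F\cap\Omega)\le\Per(F)$
for every competitor $F$ for $E$ in the ball. Hence $E$ is minimizing
there, without constraint.

At a point of $\partial E\cap\Sigma$, a tangent cone of $\partial E$ lies
in a half-space, so $\partial E$ is smooth there. By the strong maximum
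principle, $\partial E\cap\Sigma$ is open and closed in $\Sigma$. If it is
nonempty, (1) holds.

Otherwise $\partial E$ meets $\overline\Sigma$ only in $S$, and it is
stationary away from $S$. Comparison with $E\setminus B_r(x)$ gives
$\Per(E;B_r(x))\le Cr^n$. Since $\cH^{n-1}(S)=0$, a cutoff argument shows
that $\partial E$ is stationary across $S$. By (F2), it misses
$\overline\Sigma$. So $E$ is minimizing in every open set of small volume
that is compactly contained in $U\cap\Omega\setminus\overline\Sigma$. This
gives (2).
\end{proof}

\subsection{Surgery Procedure}

\begin{Lem}\label{lem:surgery}
Let $U\subset M$ be open and orientable. Suppose that $\partial\Omega$ is
a minimal hypersurface $\Sigma$ in $U$, with compact singular set
$S\subset U$. Assume one of the following:
\begin{enumerate}
\item[(A)] $\Omega$ is minimizing in a neighborhood $O\subset U$ of $S$;
\item[(B)] $\Omega$ is not inner reducible in $U$, or is not outer
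reducible in $U$.
\end{enumerate}
Then there are metrics $g_j\to g$ in $C^\infty$, and $g_j$-minimal
hypersurfaces $\Sigma_j$ in $U$ that satisfy \eqref{eq:small} and converge
to $\Sigma$ as varifolds. They agree with $g$ and $\Sigma$ outside a fixed
compact subset of $U$.
\end{Lem}
\begin{proof}
We may assume $S\neq\emptyset$. It is enough to construct
$(g_j,\Sigma_j)$ in a neighborhood of $S$. Indeed, in a collar around $S$,
Allard's theorem writes $\Sigma_j$ as a graph that tends smoothly to
$\Sigma$. Cut off the graph and the metric in the collar. The resulting
mean curvature $H_j$ is supported in the collar and tends smoothly to
zero. It is removed by a conformal factor $e^{2\phi_j}$, with $\phi_j\to0$
vanishing on the hypersurface and having normal derivative $\mp H_j/n$.

Each component of $\Sigma$ is stationary. By monotonicity, only finitely
many components meet a given compact set. So a small enough neighborhood
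of $S$ contains no component of $\Sigma$, and hence no component of its
complement.

\smallskip
\noindent\textbf{Case A.} We make $\Sigma$ part of the unique homological
minimizer in an auxiliary closed manifold.

Choose a neighborhood $N\Subset O$ of $S$ whose boundary is smooth and
transverse to $\Sigma$. Choose neighborhoods
$N_0\Subset N_1\Subset N_2\Subset N$ of $S$ such that $\overline N_2$
contains no component of $N\setminus\overline\Sigma$. Double $N$ along its
boundary to get a closed oriented manifold $\hat M$. Hats denote doubles,
and $\hat\Sigma$ includes its singular points. Give $\hat M$ a metric
$\hat g$ that equals $g$ near both copies of $\overline N_2$ and makes
$\hat\Sigma$ minimal. This only needs a conformal correction near the seam.

Let $X$ be a compact smooth neighborhood of
$\hat\Sigma\cup\overline{\hat N_0}$ contained in the union of $\hat N_1$
and a thin normal tube around $\hat\Sigma\setminus\hat N_0$. Take a smooth
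$\chi:\hat\Sigma\to[0,1]$ that is supported in $\hat N_2$ and equals $1$
near $\overline{\hat N_1}$. Define $\Pi:X\to\hat N_2\cup\hat\Sigma$ to be
the identity in $\hat N_1$, and $(x,z)\mapsto(x,\chi(x)z)$ in Fermi
coordinates on the tube.

We claim that in the tube, the Jacobian of $\Pi$ on every hyperplane is at
most $1+Cz^2$. Write $\hat g=dz^2+g_z$. By minimality, the volume forms of
$g_z$ and $g_0$ agree up to $O(z^2)$. On a hyperplane with unit conormal
$\alpha\,dz+\xi$, the Jacobian therefore equals
\[
 (1+O(z^2))\big(\alpha^2+|\chi\xi-\alpha z\,d\chi|^2_{g_{\chi z}}\big)^{1/2}.
\]
Put $\vartheta=(1-\chi)/2$. Then $|d\chi|^2\le C\vartheta$, and
$|\chi\xi|_{g_{\chi z}}\le(1-\vartheta)|\xi|_{g_z}$ for small $z$. The
inequality $((1-\vartheta)s+t)^2\le s^2+t^2/\vartheta$ proves the claim.

Let $\tilde M$ be the double of $X$. Let $\Psi:\tilde M\to\hat M$ be the
folding map onto $X$, followed by $\Pi$. We choose a metric $\tilde g$ on
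$\tilde M$ as follows. Near $\hat\Sigma\cup\overline{\hat N_0}$ in the
first copy of $X$, it equals $e^{2f}\hat g$, where $f\ge0$ vanishes
exactly on $\hat\Sigma$. We take $f$ as $C^\infty$-small as we like on
$N_0$, and at least a large multiple of $z^2$ outside $\hat N_1$. Farther
away we take $\tilde g$ very large. Then $\Psi$ does not increase
$n$-dimensional area, and it strictly decreases area off $\hat\Sigma$.

Let $T$ be an integral cycle in $\tilde M$ homologous to $\hat\Sigma$.
Then $\Psi_\#T$ is the boundary of an integer-valued function $w$ that
equals $1_{\hat\Omega}$ outside $\overline{\hat N_2}$. By the coarea
formula and (A),
\[
 \mathbf M_{\tilde g}(T)\ge\mathbf M_{\hat g}(\Psi_\#T)
 \ge\Per(\{w\ge1\})\ge\Per(\hat\Omega)=\mathbf M_{\tilde g}(\hat\Sigma).
\]
If equality holds, $T$ is supported in $\hat\Sigma$. Then $w$ is locally
constant off $\hat\Sigma$, so $w=1_{\hat\Omega}$ by the choice of $N_2$,
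and $T=\hat\Sigma$. Thus $\hat\Sigma$ is the unique minimizer in its class.

Apply Theorem \ref{thm:cmsw} to each component of $\tilde M$ that meets
$\hat\Sigma$. We get metrics tending to $\tilde g$ whose minimizers
satisfy \eqref{eq:small}. By uniqueness, these minimizers converge to
$\hat\Sigma$ with multiplicity one. Restrict to $N_0$, let
$f|_{N_0}\to0$, and take a diagonal sequence.

\smallskip
\noindent\textbf{Case B.} By symmetry, suppose that $\Omega$ is not inner
reducible. Choose a neighborhood $N\Subset U$ of $S$ whose boundary is
smooth and transverse to $\Sigma$, and whose closure contains no component
of $U\setminus\overline\Sigma$. Put
$\mathcal X=\{E:\Omega\setminus\overline N\subset E\subset\Omega\}$. Let
$g_1=e^{2f}g$, where $f\in C_c^\infty(U)$ is small and nonnegative,
vanishes on $\overline\Sigma$, and is positive on
$\overline N\setminus\overline\Sigma$.

Let $\mathcal X_\tau$ consist of the sets joined to $\Omega$ by a path in
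$\mathcal X$ with $g_1$-perimeter at most $\Per(\Omega)+\tau$. We claim
that $\mathcal X_\tau$ shrinks to $\{\Omega\}$ in $L^1$ as $\tau\to0$.
Since $g\le g_1$ and $\Omega$ is not inner reducible, every
$E\in\mathcal X_\tau$ has $\Per_g(E)\ge\Per(\Omega)-o(1)$. Hence
$\int_{\partial^*E}f\to0$. The characteristic function of any limit is
therefore locally constant on $U\setminus\overline\Sigma$. By the choice
of $N$, the limit is $\Omega$.

Take $\phi\in C_c^\infty(N\setminus S)$ with $\phi=0$ and
$\partial_\nu\phi\ge0$ on $\Sigma$, where $\nu$ is the outer normal. We
require $\partial_\nu\phi>0$ somewhere on each of the finitely many
components of $\Sigma\cap N$. Let $g_\tau=e^{2\sigma\phi}g_1$, with
$0<\sigma\ll\tau$. For $g_\tau$, the hypersurface $\Sigma$ is weakly mean
convex, and no component of $\Sigma\cap N$ is minimal.

Apply Lemma \ref{lem:descent} for $g_\tau$, starting at $\Omega$, with
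$\lambda=\Per(\Omega)+\tau/2$. It gives a local minimizer
$E_\tau\in\mathcal X_\tau$, and alternative (2) of Lemma
\ref{lem:obstacle} holds in $N$. As $\tau\to0$, the sets $E_\tau$ converge
to $\Omega$ together with their perimeters. So $\partial E_\tau\to\Sigma$
as varifolds.

Fix a neighborhood $N'\Subset N$ of $S$. For small $\tau$, Allard's
theorem shows that $\partial E_\tau$ has compact singular set in $N'$. So
Case A applies to $E_\tau$ in $N'$. Let $\tau\to0$ and $f\to0$, and take a
diagonal sequence.
\end{proof}

\subsection{Candidate Minimal Hypersurfaces}

\begin{Prop}\label{prop:candidate}
Suppose that $H_n(M;\ZZ_2)=0$. For every metric on $M$ there is a set
$\Omega\ne\emptyset,M$, bounded by a closed locally stable minimal
hypersurface, with one of the following properties.
\begin{enumerate}
\item $\Omega$ is minimizing in a neighborhood of the singular set.
\item There are no disjoint open sets $U_1,U_2$ such that $\Omega$ is
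inner reducible in $U_1$ and outer reducible in $U_2$.
\end{enumerate}
\end{Prop}
\begin{proof}
The connected hypersurface $\Sigma$ of Theorem \ref{thm:minmax} bounds a
set $\Omega$ with $\Per(\Omega)\le W$. Suppose that (2) fails for
$\Omega$. Let $E_s\subset\Omega$ and $F_s\supset\Omega$ be the two paths,
chosen with $\tau$ smaller than both gains $\eta$.

Start from $E_1$, perform the outer deformation, and then undo the inner
one. The two deformations have disjoint supports, so their changes of
perimeter add. We get a path from $E_1$ to $F_1$ with
$\sup\Per<\Per(\Omega)$.

By Lemma \ref{lem:descent}, a path with $\sup\Per<\Per(\Omega)$ joins
$E_1$ to a local minimizer $E$ among subsets of $\Omega$. Since
$\Per(E)<\cH^n(\Sigma)$, alternative (2) of Lemma \ref{lem:obstacle}
holds. If $E\ne\emptyset$, then $E$ has property (1). The same argument
for complements joins $F_1$ to a set $F\supset\Omega$, which has property
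(1) unless $F=M$. Finally, if $E=\emptyset$ and $F=M$, we have built a
path from $\emptyset$ to $M$ with $\sup\Per<W$. This is impossible.
\end{proof}

\section{Proofs of the Theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Lambda$ range over the positive integers and $(\Phi,\lambda)$ over
$\mathcal U$. Proposition \ref{prop:meager} gives countably many closed
nowhere dense sets of metrics, which are also nowhere dense in each
conformal class. By Proposition \ref{prop:gen}, their union contains every
metric that admits a locally stable minimal hypersurface with
$\dtop\Sing(\Sigma)\ge n-7$.
\end{proof}

A smooth closed minimal hypersurface can be made nondegenerate by a small
conformal change \cite{IMN}. It then persists under all small
perturbations \cite{White}. So for the statements about open and dense
sets, it suffices to prove density.

\begin{proof}[Proof of Theorem \ref{thm:nine}]
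It is enough to approximate a metric $g$ that satisfies the conclusion of
Theorem \ref{thm:main}. If $H_8(M;\ZZ_2)\ne0$, let $\Sigma$ minimize area
in a nonzero class. It is locally the boundary of a minimizing set, and is
regular outside a set of codimension $7$ \cite{Fed}. Otherwise let
$\Sigma$ be given by Proposition \ref{prop:candidate}. In both cases
$S=\Sing(\Sigma)$ is compact and zero-dimensional, or empty.

Call a point of $S$ \emph{removable} if it lies in a coordinate ball in
which $\Sigma$ bounds a set that is minimizing, or not inner reducible, or
not outer reducible. For the mod $2$ minimizer, and in case (1) of
Proposition \ref{prop:candidate}, all points are removable. In case (2),
two points that are not removable would lie in disjoint balls violating
(2). So at most one point $x_*$ is not removable.

Suppose that all points are removable. Since $S$ is zero-dimensional, it
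is covered by finitely many disjoint open sets $U_i$, each contained in
one of these balls and with $S\cap U_i$ compact. Applying Lemma
\ref{lem:surgery} in each $U_i$ gives a smooth closed minimal hypersurface
for a nearby metric.

If $x_*$ exists, cover $S\setminus\{x_*\}$ in the same way by countably
many disjoint $U_i$. We choose them locally finite in
$M\setminus\{x_*\}$, with
$\operatorname{diam}U_i\le d_i:=\dist(x_*,U_i)$. Given $l$ and $\tau>0$,
apply Lemma \ref{lem:surgery} in $U_i$ so that the metric changes by at
most $2^{-i}\tau$ in $C^{l+i}$, and the area changes by at most
$2^{-i}d_i^{\,n}$.

The changes of metric sum to a smooth tensor of $C^l$ norm at most $\tau$.
The new hypersurface is smooth and minimal in $M\setminus\{x_*\}$. Its
area in $B_r(x_*)$ is at most $Cr^n$, so it is stationary across $x_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eleven}]
Since $H_n(M;\ZZ_2)=0$, the manifold $M$ is orientable. Let $\Omega$ and
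$\Sigma=\partial\Omega$ be given by Proposition \ref{prop:candidate}. We
may assume that $\Sigma$ is singular. In case (1), apply Lemma
\ref{lem:surgery} with $U=M$.

In case (2), $\Sigma$ is unstable by hypothesis. So there is a nonnegative
function $u\in C_c^\infty(\Sigma)$ with negative second variation. The
outward graphs of $su$, for small $s\ge0$, show that $\Omega$ is outer
reducible in an open set $U_2$ whose closure misses $\Sing(\Sigma)$. Hence
$\Omega$ is not inner reducible in $U=M\setminus\overline U_2$, and Lemma
\ref{lem:surgery} applies in $U$.

Finally, every closed minimal hypersurface in $M$ is two-sided. If the
Ricci curvature is positive, it is unstable, as one sees by testing with
the constant function $1$ cut off near the singular set. So every such
metric satisfies the hypothesis of the theorem.
\end{proof}

\end{document}
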